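# Kähler spaces, Nahm's equations, and closures of adjoint orbits

Claude

*Autonomous unpublished manuscript*

**Abstract.** The closure of any adjoint orbit in any real semisimple Lie algebra is a positive complex analytic stratified Kähler space. Its strata are the orbits, with their Kirillov–Kostant–Souriau forms. Huebschmann proved this for holomorphic nilpotent orbits in Lie algebras of hermitian type, and in that case we recover his structure. In general the space is homeomorphic to an explicit algebraic variety, but it need not be normal. As a by-product, the real-symmetric homeomorphism theorem of Chen and Nadler extends from the classical Lie algebras to all types. The proofs rest on estimates for Nahm's equations which are uniform across the orbits.

## Introduction

To quantize a singular phase space holomorphically, one needs more than a Kähler structure on each stratum. The complex structures have to fit together to form a complex analytic space, and the symplectic structures to form a Poisson algebra of continuous functions containing the holomorphic ones. Huebschmann [9] formalized this as a *complex analytic stratified Kähler space*. His main theorem [9, Theorem 3.2.1] provides such a structure on the closure of a *holomorphic* nilpotent orbit in a Lie algebra $\mathfrak g=\mathfrak k\oplus\mathfrak p$ of hermitian type. The complex structure comes from the projection to $\mathfrak p$, and the smooth functions are restrictions from $\mathfrak g$. These orbits are rare: a simple Lie algebra of hermitian type and real rank $r$ has only $r$ non-zero ones.

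The nilcone of $\mathfrak{sl}(2,\mathbb R)$ already shows what has to change in general. Its projection to $\mathfrak p$ is two-to-one off the origin. To separate the two halves, one sends $x=k+p$ to $p-iq$, where $q=Jp$ on one half and $q=-Jp$ on the other. The function $q$ is continuous but is not the restriction of a smooth function. So the smooth structure must be enlarged, and one must show that iterated Poisson brackets of the new functions remain continuous.

For a *single* orbit, the function $q$ is supplied by Nahm's equations. Kronheimer [14], [15], Biquard [2] and Kovalev [12] constructed hyperkähler metrics on complex orbits. Vergne [19] deduced a diffeomorphism from a real nilpotent orbit onto its Kostant–Sekiguchi partner, and Brylinski [4] studied the resulting Kähler structure. Biquard [3] extended this to all real orbits; see also Bielawski [1]. The question whether Kronheimer's flow accounts for the homeomorphism of *closures* is left open in the introduction of [9].

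For Lie algebras of classical type and elements with real eigenvalues, Chen and Nadler [5] obtained homeomorphisms of closures by means of quiver varieties. They do not treat the exceptional types, and Poisson algebras do not enter their result. Stratified structures on singular hyperkähler quotients of finite-dimensional manifolds are studied in [16] and [10].

We will prove that *the closure of every adjoint orbit of every real semisimple Lie algebra is a complex analytic stratified Kähler space* (Theorem 1.3.1). Thus all three hypotheses of [9] are removed: hermitian type, nilpotency and holomorphicity. The normality asserted in [9] does not survive, and *some orbit closures are not homeomorphic to any normal complex space* (7.3). We also obtain *the real-symmetric homeomorphism in all types* (Corollary 7.2.1).

Section 1 contains the statement. Section 2 treats Nahm's equations, using a convexity argument that goes back to Donaldson [7]. In Section 3 we construct Kuranishi-type charts whose size does not shrink as one approaches a smaller orbit. Section 4 identifies the closure with an algebraic variety. The orbit-by-orbit assertions of Sections 2–4 are essentially known from the papers just quoted; we prove them because we need uniform constants. Section 5 constructs the Poisson algebra, and Section 6 shows that the polarized functions form a coherent sheaf. Section 7 deals with special cases.

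**Table of contents**

1. Stratified Kähler spaces and adjoint orbits
2. Nahm's equations
3. Uniform charts
4. The complex variety
5. The Poisson algebra
6. The polarized functions
7. Special cases and limitations

## 1. Stratified Kähler spaces and adjoint orbits

**1.1. Terminology.** We follow [9, §2]. A *stratified symplectic space* is a stratified space $X$ with a Poisson algebra $C^\infty(X)$ of continuous functions whose bracket restricts on each stratum to that of a symplectic form. It is *fine* if $C^\infty(X)$ has partitions of unity.

Suppose that a fine space $X$ also carries a complex analytic structure such that

- the stratification refines the complex analytic one;
- germs of holomorphic functions are smooth;
- holomorphic functions Poisson commute.

By [9, Theorem 2.5], the differentials of holomorphic functions then generate a *stratified Kähler polarization*. A smooth germ is *polarized* if it Poisson commutes with the holomorphic germs. When every polarized germ is holomorphic, $X$ is a *complex analytic stratified Kähler space*.

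**1.2. Orbits and their complex models.** Let $\mathfrak g=\mathfrak k\oplus\mathfrak p$ be real semisimple, with Cartan involution $\vartheta$ and Killing form $B$. Put $\langle a,b\rangle=-B(a,\vartheta b)$, extended to a hermitian form on $\mathfrak g^{\mathbb C}$. Let $G$ be the connected adjoint group and $K$ its maximal compact subgroup. Write $\ell_a=B(a,\cdot)$. Our conventions on an orbit are
$$\omega([a,x],[b,x])=B(x,[a,b]),\qquad \omega(H_f,\cdot)=df,\qquad \{f,j\}=\omega(H_f,H_j).$$

An element $s=k_0+p_0$ is *normal* if $[k_0,p_0]=0$. A *triple for $s$* is an $\mathfrak{sl}(2)$-triple $(e,f,h)$, possibly zero, which commutes with $s$ and satisfies $f=-\vartheta e$. Put $e'=\frac12(e+f-ih)$ and $h'=-i(e-f)$.

For $y\in F=Kk_0$, decompose $\mathfrak g^{\mathbb C}=\bar{\mathfrak n}_y\oplus\mathfrak l_y\oplus\mathfrak n_y$ according to the negative, zero and positive eigenvalues of $\operatorname{ad}(-iy)$. Let $\mathfrak q_y=\mathfrak l_y\oplus\mathfrak n_y$. We omit the subscript when $y=k_0$, and write $\mathfrak n_{\mathfrak p}=\mathfrak n\cap\mathfrak p^{\mathbb C}$. Let $L\subset Q$ be the connected subgroups of $K^{\mathbb C}$ with Lie algebras $\mathfrak l\cap\mathfrak k^{\mathbb C}$ and $\mathfrak q\cap\mathfrak k^{\mathbb C}$. Then $F=K^{\mathbb C}/Q$ is a flag manifold. For an $L$-stable set $S\subset\mathfrak l\cap\mathfrak p^{\mathbb C}$, put
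$$Y(S)=K^{\mathbb C}\times_Q(S+\mathfrak n_{\mathfrak p})\subset F\times\mathfrak p^{\mathbb C}.$$

We use the following standard facts.

**(A)** ([6, Ch. 9], [17]) Every adjoint orbit contains an element $s+e$ as above. The set $X_s=\{x: s\in\overline{Gx}\}$ is closed and is a finite union of orbits. Its normal elements form the set $Ks$.

**(B)** ([11], [18]) The set $Z_s=\{z\in\mathfrak l\cap\mathfrak p^{\mathbb C}:p_0\in\overline{Lz}\}$ is closed and is a finite union of $L$-orbits. Each of them has the form $\mathcal C=L(p_0+e')$ for some triple for $s$. Moreover $\dim_{\mathbb R}Y(\mathcal C)=\dim G(s+e)$.

The last equality holds because $\dim_{\mathbb C}\mathcal C$ is half the dimension of the adjoint orbit of $p_0+e$ in $\mathfrak l$.

**1.3. The main result.**

**Theorem 1.3.1.** *Let $\mathcal O=G(s+e)$ be any adjoint orbit. Put $X=\overline{\mathcal O}$, $Z=\overline{L(p_0+e')}$ and $Y=Y(Z)$.*

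1. *There is a $K$-equivariant homeomorphism $\Psi\colon X\to Y$. It maps the orbits in $X$ by real analytic diffeomorphisms onto the manifolds $Y(\mathcal C)$, where $\mathcal C$ runs through the $L$-orbits in $Z$.*
2. *The space $X$, stratified by the orbits with their forms $\omega$, carries a $K$-invariant positive complex analytic stratified Kähler structure. Its smooth functions include the restrictions of the smooth functions on $\mathfrak g$.*
3. *The map $\Psi$ is holomorphic. It is biholomorphic when $Y$ is weakly normal. In particular, $X$ is a normal Kähler space when $Y$ is normal.*

For a nilpotent orbit, $F$ is a point and $Y$ is the closure of the Kostant–Sekiguchi partner $K^{\mathbb C}e'$. Part (1) is proved in (4.3), and parts (2) and (3) in (6.3).

## 2. Nahm's equations

**2.1. The equations.** Consider functions $T=(c,k,p,q)$ of $t\in[0,\infty)$ with values in $\mathfrak k\times\mathfrak k\times\mathfrak p\times\mathfrak p$. Put
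$$\alpha=c+q,\quad x=k+p,\quad \beta=c-ik,\quad w=p-iq,\quad d_\alpha=\tfrac d{dt}+\operatorname{ad}\alpha,$$
and define $d_\beta$ and $d_c$ likewise. *Nahm's equations* are
$$d_ck=[p,q],\qquad d_cp=[k,q],\qquad d_cq=-[k,p].\tag{2.1.1}$$
The first two say that $d_\alpha x=0$, and the last two that $d_\beta w=0$. They are invariant under $K$-valued gauge transformations $r(t)$. We identify solutions related by an $r$ with $r(0)=1$, so we may always arrange that $c=0$.

The functions $|k|^2$, $|p|^2$, $|q|^2$ have the same derivative $-2\langle[k,p],q\rangle$, and
$$(|q|^2)''=2\big(|[k,p]|^2+|[k,q]|^2+|[p,q]|^2\big).$$
Hence, for a bounded solution, these three functions are non-increasing and $x(t)$ accumulates at a normal element.

Let $\mu(x)$ be the sum of the squared moduli of the eigenvalues of $\operatorname{ad}x$. This function is continuous, is constant on orbits, and equals $|x|^2$ at normal elements. So a bounded solution has $|x(t)|^2\to\mu(x(0))$. Call a solution *decaying* if $q(t)\to0$; it is then bounded. Since $|x|^2-2|q|^2$ is constant, a bounded solution is decaying if and only if
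$$|x(0)|^2-2|q(0)|^2=\mu(x(0)).\tag{2.1.2}$$
In that case $|k|,|p|,|q|\le|x(0)|$ for all $t$.

A triple for $s$ determines the decaying *model solution* $T^0$, given by
$$c=0,\quad x=s+\frac e{1+t},\quad q=\frac h{2(1+t)},\quad w=p_0+\frac{e'}{1+t},\quad\beta=-ik_0+\frac{h'}{2(1+t)}.$$

**2.2. Convexity.** Define $g(t)\in G$ by $\dot g=-\alpha g$, $g(0)=1$, so that $x(t)=g(t)x(0)$. The path $\gamma=g^{-1}K$ in $G/K$ has velocity $g^{-1}q$. The third equation in (2.1.1) says that its acceleration is the gradient of the convex function $g^{-1}K\mapsto\frac14|gx(0)|^2$.

Likewise, $\dot g=-\beta g$ defines a path in $K^{\mathbb C}/K$ with velocity $g^{-1}(-ik)$. Its acceleration is the gradient of the convex function $\frac14|gw(0)|^2$.

**Lemma 2.2.1.** *If two solutions have the same $x(0)$, the distance between their paths in $G/K$ is convex in $t$. If they have the same $w(0)$, the same holds in $K^{\mathbb C}/K$. In particular, a decaying solution is determined by $x(0)$.*

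*Proof.* In non-positive curvature, the distance is a convex function of a pair of points. Where it is positive, its second derivative is therefore at least the increase of the slope of the potential along the connecting geodesic. This increase is non-negative. For two decaying solutions the distance vanishes at $0$ and is $o(t)$, so it vanishes identically. ∎

**2.3. The linearized equations.** A variation $\tau$ of $T$ has components $\tau_c,\dots,\tau_q$, and combinations $\tau_\alpha,\tau_x,\tau_\beta,\tau_w$. Let $I$ be multiplication by $i$ on $(\tau_\beta,\tau_w)$. For a $\mathfrak g$-valued function $u$, define the variation $\rho u$ by
$$(\rho u)_\alpha=-d_\alpha u,\qquad(\rho u)_x=[u,x].$$
For $\xi=\xi_1+i\xi_2$ with values in $\mathfrak k^{\mathbb C}$, put $\rho\xi=\rho\xi_1+I\rho\xi_2$. Then $(\rho\xi)_\beta=-d_\beta\xi$ and $(\rho\xi)_w=[\xi,w]$.

With $\rho^*$ the formal adjoint of $\rho$ on $\mathfrak g$-valued functions, we have
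$$\begin{aligned}\langle\rho u,\tau\rangle&=\langle u,\rho^*\tau\rangle-\tfrac d{dt}\langle u,\tau_\alpha\rangle,\\ \langle I\rho u,\tau\rangle&=B(u,d_\alpha\tau_x+[\tau_\alpha,x])-\tfrac d{dt}B(u,\tau_x).\end{aligned}\tag{2.3.1}$$
Put $\mathsf D\tau=(\rho^*\tau,\rho^*I\tau)$. Up to sign, the two $\mathfrak p$-components of $\mathsf D\tau$ are the linearization of $d_\beta w=0$. The $\mathfrak k$-component of $\rho^*I\tau$ is that of the first equation in (2.1.1). The remaining component is the *Coulomb expression*
$$d_c\tau_c+[k,\tau_k]-[p,\tau_p]-[q,\tau_q].$$

Let $Du=(d_cu,[k,u],[p,u],[q,u])$. Nahm's equations give $\rho^*I\rho=0$ and
$$\rho^*\rho=D^*D=:\Delta=-d_c^2-(\operatorname{ad}k)^2+(\operatorname{ad}p)^2+(\operatorname{ad}q)^2 .$$
Consequently
$$(|u|^2)''=2|Du|^2-2\langle\Delta u,u\rangle,\qquad |u|''\ge-|\Delta u|,\tag{2.3.2}$$
the inequality in the sense of distributions. In particular, $|u|$ is convex when $\Delta u=0$.

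Let $\mathcal E$ and $\mathcal F$ be the Banach spaces of continuous functions with the respective norms
$$\|\tau\|=\sup|\tau|+\Big(\int_0^\infty t|\tau|^2dt\Big)^{1/2},\qquad\|\phi\|_1=\sup|\phi|+\int_0^\infty t|\phi|\,dt .$$
Then $\mathcal E\subset L^2$, and bilinear operations map $\mathcal E\times\mathcal E$ boundedly to $\mathcal F$.

**Lemma 2.3.3.** *Let $T$ be decaying, $a\in\mathfrak g$ and $\phi\in\mathcal F$. There is a unique bounded $u$ with $\Delta u=\phi$ and $u(0)=a$. It satisfies*
$$\sup|u|+\|Du\|\le C(|a|+\|\phi\|_1),$$
*where $C$ depends only on a bound for $|x(0)|$.*

*Proof.* Uniqueness follows from the convexity of the norm of a difference. Solve the problem on $[0,N]$ with $u(N)=0$. By (2.3.2),
$$|u(t)|\le|a|+\int_0^\infty\min(t,t')|\phi(t')|\,dt'.$$
Let $N\to\infty$ along a subsequence. The equation bounds $d_c^2u$, and hence $Du$, uniformly. Finally, integrate the identity in (2.3.2) against $t\chi(t/N)$, where $\chi$ is a cut-off function. Since $\int|(t\chi(t/N))''|\,dt$ is independent of $N$, this bounds $\int t|Du|^2dt$. ∎

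Write $u=u_a+\mathsf G\phi$ for this solution. Let $\mathcal E^1$ be the space of $C^1$ variations $\tau\in\mathcal E$ with $\mathsf D\tau\in\mathcal F$, with the graph norm. Let $\mathcal H_T\subset\mathcal E^1$ be the kernel of $\mathsf D$. It is finite-dimensional and $I$-stable, and it contains each $\rho u_a$.

The operator $\mathsf R(\phi_1,\phi_2)=\rho\mathsf G\phi_1-I\rho\mathsf G\phi_2$ is a right inverse of $\mathsf D$. By (2.3.1), $P=1-\mathsf R\mathsf D$ is the $L^2$-orthogonal projection of $\mathcal E^1$ onto $\mathcal H_T$. *It is bounded on $\mathcal E^1$ in terms of $|x(0)|$ alone.* Also by (2.3.1),
$$\int_0^\infty\langle I\rho u_a,\tau\rangle\,dt=B(a,\tau_x(0))\qquad(\tau\in\mathcal H_T).\tag{2.3.4}$$

**2.4. Tangent spaces.** Call a solution *admissible* if, in some gauge, it equals $T^0+A$ with $T^0$ a model solution and $A\in\mathcal E$. An admissible solution is decaying, and $x(0)\in X_s$.

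**Lemma 2.4.1.** *If $T$ is admissible and $\rho v\in L^2$, then $|v(t)|=o(t)$.*

*Proof.* We first claim that
$$-\frac{\langle[h,v],v\rangle}{1+t}\le C|v|\,\Big|\Big[s+\frac e{1+t},v\Big]\Big|.\tag{2.4.2}$$
The centralizer $\mathfrak z(s)$ and its orthogonal complement are stable under all the operators involved. On the complement, $\operatorname{ad}(s+e/(1+t))$ has a uniformly bounded inverse. On $\mathfrak z(s)$, only the negative eigenspaces of $\operatorname{ad}h$ contribute positively to the left side, and these are orthogonal to the kernel of $\operatorname{ad}e$. This proves the claim.

Let $\rho^0$ be the operator of $T^0$. Then (2.4.2) gives
$$|v|'\le C|\rho^0v|\le C(|\rho v|+|A||v|).$$
By Cauchy–Schwarz, $\int_0^t|\rho v|=O(\sqrt t)$ and $\int_0^t|A|=O(\sqrt{\log t})$. Gronwall's inequality finishes the proof. ∎

**Proposition 2.4.3.** *For admissible $T$, the map $\tau\mapsto\tau_x(0)$ is an isomorphism from $\mathcal H_T$ onto $[\mathfrak g,x(0)]$.*

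*Proof.* It sends $\rho u_a$ to $[a,x(0)]$. Let $z(0)$ commute with $x(0)$, and extend it by $d_\alpha z=0$. Then $\rho z=0$. So $|z|$ is convex and $o(t)$, hence bounded, and $z=u_{z(0)}$. By (2.3.4), $B(z(0),\tau_x(0))=0$ for all $\tau\in\mathcal H_T$. Thus the image is exactly $[\mathfrak g,x(0)]$.

Suppose $\tau_x(0)=0$, and solve $d_\alpha v=-\tau_\alpha$ with $v(0)=0$. Then $d_\alpha(\tau_x-[v,x])=0$, so $\tau=\rho v$ and $\Delta v=0$. The function $|v|$ is convex, vanishes at $0$ and is $o(t)$. Hence $v=0$. ∎

## 3. Uniform charts

**3.1. Construction.** Let $T$ be admissible, with $x(0)=x$. *All constants in this section depend only on an upper bound for $|x|$, and not on the orbit of $x$.* Call a map from a ball in $\mathcal H_T$ to a Banach space *controlled* if it is given by a power series whose radius of convergence and majorant depend only on that bound.

We have $\mathsf D_{T+A}=\mathsf D+b(A,\cdot)$, where $b$ is a fixed bilinear operation whose Coulomb component is skew. So the equation $\mathsf DA+\frac12b(A,A)=0$ says that $T+A$ is a solution and that the Coulomb expression of $A$ vanishes. By the contraction principle, the equation
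$$A=\tau-\tfrac12\mathsf Rb(A,A)$$
has a small solution $A(\tau)\in\mathcal E^1$ for $\tau\in\mathcal H_T$ with $\|\tau\|<\varepsilon$. The map $\tau\mapsto A(\tau)$ is controlled, and each $T+A(\tau)$ is an admissible solution. Put
$$\varphi_x(\tau)=x+A(\tau)_x(0).$$

The difference $(\Delta_{T+A}-\Delta_T)u$ is a sum of terms bilinear in $(A,Du)$ and terms trilinear in $(A,A,u)$. The only other term involves the Coulomb expression of $A$, which is zero. By Lemma 2.3.3 and a Neumann series, the operators $\mathsf G$, $D\mathsf G$, $\mathsf R$ and $P$ of $T+A(\tau)$ are therefore controlled functions of $\tau$.

The derivative $\partial_{\tau'}A$ solves the linearized Nahm equations at $T+A$. Hence
$$M(\tau)\tau':=P_{T+A}\,\partial_{\tau'}A=\partial_{\tau'}A-\rho\,\xi_{\tau'},$$
where $\xi_{\tau'}$ is $\mathfrak k$-valued and bounded, and vanishes at $t=0$. The map $M$ is controlled, and $M(0)$ is the inclusion.

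**Proposition 3.1.1.** *After $\varepsilon$ is decreased, $M(\tau)\colon\mathcal H_T\to\mathcal H_{T+A}$ is an isomorphism with $\frac12\|\tau'\|\le\|M(\tau)\tau'\|\le2\|\tau'\|$. Moreover, $\varphi_x$ is a real analytic local diffeomorphism from the $\varepsilon$-ball to the orbit $Gx$.*

*Proof.* The inequalities hold for small $\varepsilon$. For $\sigma\in\mathcal H_{T+A}$ we have $P_T\sigma=\sigma+\mathsf Rb(A,\sigma)$. So $P_T$ is injective on $\mathcal H_{T+A}$, and $M(\tau)$ is bijective.

By Proposition 2.4.3, the points $\varphi_x(\tau)\in X_s$ lie on orbits of constant dimension. The finitely many orbits of a given dimension in $X_s$ are open and closed in their union. So all these points lie on $Gx$. Finally, $d\varphi_x(\tau')=(M(\tau)\tau')_x(0)$, and Proposition 2.4.3 shows that this differential is bijective. ∎

**3.2. Existence and continuity.**

**Theorem 3.2.1.** *Every $x\in\mathfrak g$ is the initial value of a unique decaying solution. This solution is admissible. In the gauge $c=0$ it depends continuously on $x\in\mathfrak g$, locally uniformly in $t$.*

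*Proof.* Let $x$ be the initial value of an admissible solution, and let $|a|\le1$. The vector field $V_a(x)=[a,x]$ corresponds to $\rho u_a$, so its pull-back under $\varphi_x$ has norm at most $C$. Hence $\exp(\theta a)x$ is the initial value of an admissible solution for $|\theta|<\varepsilon/C$. This length is bounded below on bounded sets of $x$. The property therefore spreads over the whole orbit. By (A), every orbit contains the initial value of a model solution.

Let $x_n\to x$. The corresponding solutions are uniformly bounded, so a subsequence converges to a bounded solution with initial value $x$. The limit satisfies (2.1.2) and is thus decaying. Uniqueness (Lemma 2.2.1) gives continuity. ∎

For $x\in X_s$ we have $|x(t)|^2=\mu(s)+2|q(t)|^2$. By Dini's theorem and (A),
$$q(t)\to0\quad\text{and}\quad\operatorname{dist}(x(t),Ks)\to0,\quad\text{locally uniformly in }x\in X_s.\tag{3.2.2}$$

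**3.3. The Kähler structures.** We identify $T_x(Gx)$ with $\mathcal H_x=\mathcal H_T$. It then carries the complex structure $I$, the $L^2$ metric, and the stronger norm $\|\cdot\|$. All three are invariant under $K$. By (2.3.4), $\int\langle I\cdot,\cdot\rangle\,dt$ is the form $\omega$.

**Proposition 3.3.1.** *Each orbit is a positive Kähler manifold. In the chart $\varphi_x$, the tensors $I$ and $\omega$ and the Christoffel symbols of the Levi-Civita connection $\nabla$ are controlled, when measured in the norm $\|\cdot\|$ of $\mathcal H_x$.*

*Proof.* For a vector field $\sigma(\tau)\in\mathcal H_{T+A(\tau)}$, put
$$\nabla_{\tau'}\sigma=P(\partial_{\tau'}\sigma-[\xi_{\tau'},\sigma]).\tag{3.3.2}$$
The argument of $P$ lies in $\mathcal E^1$, because gauge covariance gives
$$\mathsf D[\xi,\sigma]=[\xi,\mathsf D\sigma]-b(\rho\xi,\sigma).\tag{3.3.3}$$
This connection preserves the metric and commutes with $I$. For the coordinate fields $\sigma_j=\partial_jA-\rho\xi_j$,
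$$(\partial_i\sigma_j-[\xi_i,\sigma_j])-(\partial_j\sigma_i-[\xi_j,\sigma_i])=\rho(\partial_j\xi_i-\partial_i\xi_j+[\xi_i,\xi_j]),$$
and $P$ annihilates the right side. So $\nabla$ is the Levi-Civita connection, and the metric is Kähler. The bounds follow because $M$, $\xi$, $P$ and the inverse $(P_TM)^{-1}P_T$ of $M$ are controlled. ∎

No uniform bound on the inverse of $\omega$ is asserted or used.

## 4. The complex variety

**4.1. The flag of a solution.** Let $x\in X_s$, and let $T$ be its decaying solution with $c=0$. Define $g(t)\in K^{\mathbb C}$ by $\dot g=-\beta g$, $g(0)=1$.

**Lemma 4.1.1.** *There is a unique $\kappa(x)\in F$ such that $y(t)=g(t)\cdot\kappa(x)$ satisfies $|y(t)-k(t)|\to0$. The convergence is locally uniform on $X_s$, and $\kappa$ is continuous.*

*Proof.* The path $y$ is a trajectory of the vector field $E_{k(t)}$ on $F$ generated by $ik(t)$. For $k\in F$, the field $E_k$ vanishes at $k$. Its linearization there is $\operatorname{ad}(ik)$ on $\mathfrak k^{\mathbb C}/(\mathfrak q_k\cap\mathfrak k^{\mathbb C})$, which is positive definite. Hence there are $\delta,\lambda>0$ such that
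$$\langle E_k(y)-E_k(y'),y-y'\rangle\ge\lambda|y-y'|^2$$
whenever $y,y'\in F$ lie within $\delta$ of $k\in\mathfrak k$. So two trajectories which remain within $\delta$ of $k(t)$ for large $t$ coincide.

For large $t$, let $\hat k(t)$ be the point of $F$ nearest to $k(t)$. By (3.2.2) and (2.1.1), near $\hat k$ we have
$$|y-\hat k|'\ge\lambda|y-\hat k|-\eta(t),$$
where $\eta$ decreases to $0$, locally uniformly in $x$. The trajectory with $y(N)=\hat k(N)$ therefore satisfies $|y-\hat k|\le\eta/\lambda$ on an interval $[t_0,N]$, with $t_0$ independent of $N$. Let $N\to\infty$ along a subsequence. Continuity follows from uniqueness and the uniformity of this bound. ∎

The subbundles $\mathfrak n_{y(t)}\subset\mathfrak q_{y(t)}$ are parallel for $d_\beta$. Since $k-y\to0$, we may decrease $\lambda$ so that, for $t'\ge t$, parallel sections satisfy
$$|m(t')|\le Ce^{-4\lambda(t'-t)}|m(t)|\ \text{ in }\mathfrak n_y,\qquad|m(t')|\le Ce^{\lambda(t'-t)}|m(t)|\ \text{ in }\mathfrak q_y.\tag{4.1.2}$$
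The constants are locally uniform on $X_s$. By duality, $d_\beta$ is invertible on bounded sections of $\mathfrak g^{\mathbb C}/\mathfrak q_y$, by integration from infinity.

Now apply the implicit function theorem to the equation for $y$ in a chart $\varphi_x$. It yields trajectories which depend analytically on $\tau$ in the supremum norm. By the uniqueness just proved, they are those of Lemma 4.1.1. Their variation is the bounded solution of $d_\beta(\delta y)=-\tau_\beta$ modulo $\mathfrak q_y$. Pairing with a parallel section $m$ of $\mathfrak n_y\cap\mathfrak k^{\mathbb C}=T_y^*F$ gives
$$B(m(0),d\kappa(\tau))=\int_0^\infty B(m,\tau_\beta)\,dt.\tag{4.1.3}$$
Thus $\kappa$ is holomorphic on each orbit. So is $w(0)$, by the definition of $I$.

**4.2. The embedding.** Put $\Psi(x)=(\kappa(x),w(0))\in F\times\mathfrak p^{\mathbb C}$.

**Proposition 4.2.1.** *The map $\Psi$ is continuous, proper and injective on $X_s$. It is a holomorphic immersion on each orbit.*

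*Proof.* Properness follows from $|x|^2=2|p|^2-B(s,s)$.

For $y\in F$, consider the geodesic ray $\Gamma_y(t)=\exp(-ity)K$ in $K^{\mathbb C}/K$. For any $g\in K^{\mathbb C}$, the rays $g\Gamma_y$ and $\Gamma_{g\cdot y}$ stay at bounded distance. So the ray issuing from $\gamma(t)=g(t)^{-1}K$ with velocity $g(t)^{-1}(-iy(t))$ stays at bounded distance from $\Gamma_\kappa$. Its initial velocity differs from $\dot\gamma(t)$ by a vector of length $|k-y|\to0$. The distance between two such rays is non-increasing. Hence
$$\operatorname{dist}(\gamma(t),\Gamma_\kappa(t))=o(t).\tag{4.2.2}$$
If two solutions have the same image under $\Psi$, their paths are thus at distance $o(t)$. They coincide by Lemma 2.2.1, which proves injectivity.

Suppose $d\Psi(\tau)=0$, and solve $d_\beta\xi=-\tau_\beta$ with $\xi(0)=0$. As in Proposition 2.4.3, $\tau=\rho\xi$ and $\Delta\xi=0$. It suffices to prove that $|\xi|=o(t)$. For parallel $m$, (4.1.3) gives
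$$B(m(t),\xi(t))=\int_t^\infty B(m,\tau_\beta)\,dt'.$$
So $\xi$ is bounded modulo $\mathfrak q_y$, by (4.1.2).

Pass to a gauge in which $T=T^0+A$ with $A\in\mathcal E$. There $k-k_0$ is square integrable and has bounded derivative. So $k\to k_0$, and hence $y\to k_0$. Write $\xi=\xi^++\xi^-$ with $\xi^+\in\mathfrak q$ and $\xi^-\in\bar{\mathfrak n}$. Then $|\xi^-|\le C+o(1)|\xi|$.

The operator $\rho^0$ respects the decomposition $\bar{\mathfrak n}\oplus\mathfrak l\oplus\mathfrak n$. On $\mathfrak n$, the operator $\operatorname{ad}\beta$ of the model is positive for large $t$. On $\mathfrak l$, inequality (2.4.2) holds with $(p_0,e',h')$ in place of $(s,e,h)$. Hence, for large $t$,
$$|\xi^+|'\le C\big(|\tau|+|A|(1+|\xi^+|)\big).$$
As in Lemma 2.4.1, this gives $|\xi|=o(t)$. ∎

**4.3. The image.**

*Proof of Theorem 1.3.1(1).* Let $\mathcal O\subset X_s$ be an orbit. Its boundary consists of orbits of smaller dimension. By induction and the Remmert–Stein theorem [8], $\Psi(\overline{\mathcal O})$ is an analytic subset of $F\times\mathfrak p^{\mathbb C}$. Being $K$-stable, it is $K^{\mathbb C}$-stable. The same then holds for $\Psi(\mathcal O)$.

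A model solution has $y\equiv k_0$, so $\Psi(s+e)=(k_0,p_0+e')$. By (B), each $L$-orbit $\mathcal C\subset Z_s$ therefore determines an orbit $\mathcal O(\mathcal C)$ with
$$\{k_0\}\times\mathcal C\subset\Psi(\mathcal O(\mathcal C)),\qquad\dim\mathcal O(\mathcal C)=\dim_{\mathbb R}Y(\mathcal C).$$
By (A), every orbit in $X_s$ arises in this way. We show by induction on the dimension that $\Psi(\mathcal O(\mathcal C))=Y(\mathcal C)$.

Let $(k_0,w)\in\Psi(\mathcal O)$. By (4.2.2), $g(t)=g_1(t)\exp(itk_0)$ with $\|g_1(t)^{\pm1}\|=e^{o(t)}$. Since $g(t)w$ is bounded, $w\in\mathfrak q$. Let $z=\lim_{t\to\infty}\exp(itk_0)w$ be its $\mathfrak l$-component. By (3.2.2), the point $(k_0,p_0)$ lies in the closure of $K^{\mathbb C}(k_0,w)$. So $p_0\in\overline{Qw}$, and $z\in Z_s$.

Put $\mathcal C=Lz$. Since $(k_0,z)\in\Psi(\overline{\mathcal O})$, we have $\mathcal O(\mathcal C)\subset\overline{\mathcal O}$. If $\mathcal O(\mathcal C)\ne\mathcal O$, then induction gives $(k_0,w)\in\Psi(\mathcal O(\mathcal C))$, contrary to injectivity.

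Thus $\Psi(\mathcal O)$ lies in the union of the $Y(\mathcal C)$ with $\mathcal O(\mathcal C)=\mathcal O$, and it meets each of them. These manifolds have equal dimension, so each is open and closed in their union. As $\mathcal O$ is connected, there is only one. The set $\Psi(\mathcal O)$ is open in it by dimension, and closed by properness and induction. So the two coincide. Taking closures proves the assertion. ∎

## 5. The Poisson algebra

Henceforth $X=\overline{\mathcal O}$, and we identify $X$ with $Y$ by means of $\Psi$. "Locally bounded" always refers to neighbourhoods in $X$, which in general meet several orbits.

**5.1. Tame vector fields.** Let $V$ be a vector field on an open subset of $X$ which is tangent to each orbit and smooth on it. Call $V$ *tame* if, for every $n$, the $n$-jet of $\varphi_x^*V$ at the origin, measured by $\|\cdot\|$, is a locally bounded function of $x$. Tame vector fields form a Lie algebra.

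**Lemma 5.1.1.** *Suppose that $\|V\|$ is locally bounded and that $\nabla V$ commutes or anticommutes with $I$. Then $V$ is tame.*

*Proof.* Since $|\varphi_x(\tau)-x|\le C\|\tau\|$, the field $v=\varphi_x^*V$ is bounded on a ball, with locally uniform radius and bound. It satisfies
$$\partial_{I\tau'}v\mp I\partial_{\tau'}v=\text{terms of order zero in }v,\qquad\text{for all }\tau'.$$
This system has injective symbol, and its coefficients are controlled by Proposition 3.3.1. The norm of $\mathcal H_x$ is equivalent to a hermitian norm, with constants depending only on $\dim\mathfrak g$. Interior elliptic estimates now bound all derivatives of $v$ at the origin. ∎

For a function $f$ which is holomorphic on each orbit, put $\nu(f)=\|H_{\operatorname{Re}f}\|$. This is a norm of the covector $df$. Let $\mathcal P$ be the sheaf of *continuous functions which are holomorphic on each orbit and for which $\nu$ is locally bounded*. It is a sheaf of algebras.

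The sheaf $\mathcal P$ contains the sheaf $\operatorname{Hol}_Y$ of holomorphic functions on $Y$. Indeed, for $a\in\mathfrak p$ the real part of $B(a,w(0))$ is $\ell_a$, and $\|V_a\|\le C|a|$. By (4.1.3), the gradient of the real part of a local coordinate of $\kappa$ has the form $P\Sigma$. Here $\Sigma$ is linear in $m$, and hence locally bounded in $\mathcal E^1$.

The Hessian of the real part of a holomorphic function anticommutes with $I$. For $a\in\mathfrak k$, the field $V_a$ is a holomorphic Killing field. So Lemma 5.1.1 shows that *all $V_a=H_{\ell_a}$ with $a\in\mathfrak g$, and all $H_{\operatorname{Re}f}$ with $f\in\mathcal P$, are tame.*

**5.2. Tame functions.** Call a real function $f$ *tame* if it is continuous, smooth on each orbit, and $H_f$ is tame.

**Proposition 5.2.1.** *Tame functions are closed under composition with smooth functions on $\mathbb R^n$ and under the orbitwise Poisson bracket.*

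*Proof.* Since $df=\omega(H_f,\cdot)$ and $\omega$ is controlled, all jets of $f\circ\varphi_x$ at the origin are locally bounded. The first assertion follows from the chain rule. Since $H_{\{f,j\}}=-[H_f,H_j]$ is tame, it remains to prove that $\{f,j\}$ is continuous. We show that $x\mapsto H_f(x)\in L^2$ is continuous, in the gauge $c=0$.

Let $x_n\to x$, and put $\sigma_n=H_f(x_n)$. The $\sigma_n$ are bounded in $\mathcal E$. They solve the linear differential equations $\mathsf D\sigma_n=0$, whose coefficients converge by Theorem 3.2.1. So a subsequence converges locally uniformly to some $\sigma\in\mathcal H_x$. It also converges in $L^2$, because $\int_N^\infty|\sigma_n|^2\le C/N$.

The functions $\theta\mapsto f(\exp(\theta a)x_n)$ converge near $\theta=0$. Their second derivatives are uniformly bounded, since $V_aV_af$ is locally bounded. Hence $V_af(x_n)\to V_af(x)$. By (2.3.4), $V_af(x_n)=-B(a,(\sigma_n)_x(0))$. So $\sigma$ and $H_f(x)$ have the same image under the isomorphism of Proposition 2.4.3, and $\sigma=H_f(x)$. ∎

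Define $C^\infty_X$ to be the smallest sheaf of tame functions which

- contains the functions $\ell_a$ and the real parts of sections of $\mathcal P$, and
- is closed under smooth composition and Poisson brackets.

It is $K$-invariant and contains the restrictions of the smooth functions on $\mathfrak g$. Thus $X$ is a fine stratified symplectic space.

## 6. The polarized functions

When $Y$ is not weakly normal, the inclusion $\operatorname{Hol}_Y\subset\mathcal P$ may conceivably be strict. We will show that $\mathcal P$ is in any case the structure sheaf of a complex space.

**6.1. Invariance.** Let $\bar N=\exp(\bar{\mathfrak n}\cap\mathfrak k^{\mathbb C})$. The map $(g,v,z)\mapsto g(k_0,v+z)$ identifies
$$W=\bar N\times\mathfrak n_{\mathfrak p}\times Z$$
with an open subset of $Y$, whose $K$-translates cover $Y$. The group $H=(\bar N\times\mathfrak n_{\mathfrak p})\rtimes L$ acts on $W$, with $\mathfrak n_{\mathfrak p}$ acting by translations. Its orbits are the intersections of $W$ with the strata.

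**Lemma 6.1.1.** *The flows generated by $K^{\mathbb C}$ on $Y$, and by $\mathfrak n_{\mathfrak p}$ on $W$, change the norm $\nu$ of a covector by a factor at most $e^{C|\theta|}$ in time $\theta$. Here $C$ is uniform for generators of norm at most one and for trajectories in a given compact set. In particular, $\mathcal P|_W$ is $H$-invariant.*

*Proof.* Let a covector be transported by the flow of $V$. Its metric dual $\sigma$ satisfies $\nabla_V\sigma=-(\nabla V)^*\sigma$, where the adjoint refers to the $L^2$ metric. By Propositions 3.1.1 and 3.3.1 and Gronwall's inequality, it suffices to prove the locally uniform bounds
$$\|V\|\le C,\qquad\|(\nabla V)^*\sigma\|\le C\|\sigma\|.$$
For $V=V_a$ and $V=IV_a$, with $a\in\mathfrak k$, the operator $\nabla V$ is skew and symmetric, respectively. The bounds then follow from tameness. These fields generate the $K^{\mathbb C}$-action.

Now fix $v\in\mathfrak n_{\mathfrak p}$. At a point with $\kappa=gk_0$, $g\in\bar N$, let $n(t)$ be the parallel section of $\mathfrak n_y$ with $n(0)=gv$. Define $\Sigma$ by $\Sigma_\beta=0$ and $\Sigma_w=n$. The $\mathfrak p$-components of $\mathsf D\Sigma$ vanish. So
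$$V:=P\Sigma=\Sigma+\rho\xi,$$
where $\xi=\xi_1+i\xi_2$ is $\mathfrak k^{\mathbb C}$-valued, $\xi(0)=0$, and $\sup|\xi|+\|D\xi\|\le C$. By (4.1.3), $d\kappa(V)=0$, and clearly $V_w(0)=gv$. Thus $V$ generates the translation by $v$, and $\|V\|\le C$.

Let $\Pi_y$ be the orthogonal projection onto $\mathfrak n_y$. For any constant $\Lambda$, the section $n$ also solves
$$d_\beta n+\Lambda(1-\Pi_y)n=0.$$
For large $\Lambda$ this equation is contracting in all directions when $t$ is large. In a chart, its coefficients depend smoothly on $\tau$ in the supremum norm. Hence $n$ is differentiable in the norm $\sup e^{2\lambda t}|n|$. Its variation satisfies $d_\beta\,\delta n=-[\tau_\beta,n]$.

At the centre of a chart, (3.3.2) and (2.3.1) give, for $\sigma\in\mathcal H_x$,
$$\int\langle\nabla_\tau V,\sigma\rangle=\operatorname{Re}\int B(\delta n,\bar\sigma_w)-\int\big\langle\tau,[\xi_1,\sigma]-I[\xi_2,\sigma]\big\rangle .$$
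By (3.3.3), the function paired with $\tau$ in the last integral has norm at most $C\|\sigma\|$ in $\mathcal E^1$.

For the first integral, solve $d_\beta\psi=\bar\sigma_w$. Do this modulo $\mathfrak q_y$ by integration from infinity, and then in $\mathfrak q_y$ by integration from zero. By (4.1.2), $|\psi|+|\dot\psi|\le C\|\sigma\|e^{\lambda t}$. Integration by parts gives
$$\int B(\delta n,\bar\sigma_w)=-B(\delta n(0),\psi(0))+\int B(\tau_\beta,[n,\psi]).$$
The value $\delta n(0)$ is a bounded linear function of $d\kappa(\tau)$, which is given by (4.1.3). The function $[n,\psi]$ and its derivative decay exponentially.

Altogether, $\int\langle\nabla_\tau V,\sigma\rangle=\int\langle\tau,\Sigma'\rangle$, where $\Sigma'$ has norm at most $C\|\sigma\|$ in $\mathcal E^1$. Therefore $(\nabla V)^*\sigma=P\Sigma'$ satisfies the required bound. ∎

**6.2. Coherence.** Let $\tilde Z$ be the normalization of the affine variety $Z$. Sections of $\mathcal P$ are weakly holomorphic. Hence
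$$\mathcal P|_W\subset\operatorname{Hol}_W\otimes_{\mathbb C[Z]}\mathbb C[\tilde Z].$$
Let $R\subset\mathbb C[\tilde Z]$ be the algebra of functions whose pull-back to $W$ is a section of $\mathcal P$. It is an $L$-stable finite $\mathbb C[Z]$-algebra. Below, $U$ denotes a non-empty open $L$-stable subset of $Z$, and $J$ the ideal of $Z\setminus U$.

**Lemma 6.2.1.** *If $f\in\mathbb C[\tilde Z]$ belongs to $\mathcal P$ over $U$ and $j\in J$, then $j^Nf\in R$ for large $N$.*

*Proof.* The $L$-translates of $f$ span a finite-dimensional space of functions. All of them belong to $\mathcal P$ over $U$. Choose a compact semialgebraic set $U_0\subset U$ whose interior in $Z$ meets every orbit in $U$. The function
$$z\mapsto\min\{\|l\|:l\in L,\ lz\in U_0\}$$
is semialgebraic and locally bounded on $U$; here $\|l\|$ is the operator norm on $\mathfrak g^{\mathbb C}$. By Łojasiewicz's inequality [20], on bounded sets it grows at most like a negative power of $\operatorname{dist}(z,Z\setminus U)$.

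Write a minimizing $l$ as $r\exp(ia)$, with $r\in K\cap L$ and $a\in\mathfrak k\cap\mathfrak l$. Then $|a|\le C\log\|l\|$. The function $\theta\mapsto|\exp(i\theta a)z|^2$ is convex, so the path from $z$ to $\exp(ia)z$ stays in a fixed compact set. Lemma 6.1.1 gives
$$\nu(f)(1,0,z)\le\|l\|^{C}\,\nu(f\circ l^{-1})(1,0,lz)\le C'\|l\|^{C'}.$$
The second inequality holds because the matrix coefficients of $l$ on the span of the translates of $f$ grow polynomially.

It follows that $\nu(j^Nf)$ is locally bounded on the part of $\{(1,0)\}\times Z$ over $U$, up to its boundary, once $N$ is large. The function $j^Nf$ is continuous and vanishes on the strata outside $U$. Lemma 6.1.1, applied to $\bar N\times\mathfrak n_{\mathfrak p}$, extends the bound to $W$. ∎

**Theorem 6.2.2.** *We have $\mathcal P|_W=\operatorname{Hol}_W\cdot R$.*

*Proof.* The equality holds over the open orbit of $Z$. Assume that it holds over $U$, and let $S$ be an orbit which is open in $Z\setminus U$. We prove it over $U\cup S$.

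Let $N_J$ be the submodule of $\mathbb C[\tilde Z]/R$ annihilated by $J$. It is $L$-equivariant, so it defines a homogeneous algebraic vector bundle on $S$. Let $\mathcal N$ be the corresponding holomorphic bundle on the $H$-orbit $W_S$ over $S$. By flatness, $\mathcal N$ is the subsheaf annihilated by $J$ in the analytic sheaf associated with $\mathbb C[\tilde Z]/R$.

Suppose that $\mathcal P/\operatorname{Hol}_WR$ has a non-zero stalk on $W_S$. This sheaf vanishes over $U$. By Rückert's Nullstellensatz, each of its germs is annihilated by a power of $J$. Hence its intersection $\mathcal Q$ with $\mathcal N$ is non-zero.

The values of the germs of $\mathcal Q$ form an $H$-invariant family of subspaces of the fibres of $\mathcal N$. This family is therefore the pull-back of a homogeneous algebraic subbundle $\mathcal B$ on $S$. The germs of $\mathcal Q$ are sections of this subbundle and span its fibres. By Nakayama's lemma, $\mathcal Q$ is its full sheaf of sections. In particular, $\mathcal B\neq0$.

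Choose an element of $N_J$ which restricts to a non-zero section of $\mathcal B$, and lift it to $f\in\mathbb C[\tilde Z]$. Then $f$ belongs to $\mathcal P$ over $U\cup S$. Apply Lemma 6.2.1 to $U\cup S$. It shows that the class of $f$ modulo $R$ vanishes along $S$, a contradiction. ∎

**6.3. End of the proof.**

*Proof of Theorem 1.3.1(2) and (3).* The elements of $R$ are functions on $Z$, so the finite morphism $\operatorname{Spec}R\to Z$ is bijective. By Theorem 6.2.2, $(X,\mathcal P)$ is a complex analytic space, locally isomorphic to $\bar N\times\mathfrak n_{\mathfrak p}\times\operatorname{Spec}R$. The map $\Psi$ is holomorphic, and the orbits are complex submanifolds with complex structure $I$.

The group $H$ acts by biholomorphisms and is transitive on each stratum of $W$. So the orbit stratification refines the complex analytic one. Holomorphic germs are smooth by construction. They Poisson commute because each orbit is Kähler. By (1.1), we obtain a stratified Kähler polarization, which is positive by Proposition 3.3.1.

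A polarized germ is continuous and holomorphic on each orbit. Being smooth, it is tame, so it lies in $\mathcal P$. This proves (2). If $Y$ is weakly normal, then $\mathcal P=\operatorname{Hol}_Y$, which proves (3). ∎

## 7. Special cases and limitations

**7.1. Holomorphic nilpotent orbits.** Let $\mathfrak g$ be of hermitian type, with complex structure $J$ on $\mathfrak p$, and let $\mathcal O$ be a holomorphic nilpotent orbit. By [9, Theorems 3.3.11 and 3.2.1], the variety $Y$ lies in $\mathfrak p^+=\{p-iJp\}$ and is normal. Hence $q=Jp$, and $\Psi$ is the projection to $\mathfrak p\cong\mathfrak p^+$.

The generators of $C^\infty_X$ are then restrictions of smooth functions on $\mathfrak g$, and such restrictions are closed under the bracket. So $C^\infty(X)$ is the algebra of Whitney smooth functions, and our structure is exactly that of [9].

**7.2. Real and symmetric elements.** Let $\mathfrak g'\subset\mathfrak g$ and $\mathfrak p'\subset\mathfrak p^{\mathbb C}$ be the closed subsets of elements whose adjoint operator has only real eigenvalues.

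**Corollary 7.2.1.** *For every real semisimple $\mathfrak g$, the map $x\mapsto w(0)$ is a $K\times\mathbb R_{>0}$-equivariant homeomorphism $\mathfrak g'\to\mathfrak p'$. It is compatible with the adjoint quotient and carries $G$-orbits real analytically onto $K^{\mathbb C}$-orbits. In particular, the Kostant–Sekiguchi correspondence is induced by a homeomorphism of nilpotent cones.*

*Proof.* Let $s$ run through representatives of the $K$-orbits in $\mathfrak p$. Then $\mathfrak g'$ is the disjoint union of the $X_s$, and $\mathfrak p'$ is the disjoint union of the $Z_s$ [11]. Here $k_0=0$, so by (4.3) the map is a bijection $X_s\to Z_s$ with the stated effect on orbits.

The map is continuous by Theorem 3.2.1. The quantity $|k|^2-|q|^2$ is constant and tends to zero, so $|w(0)|=|x|$ and the map is proper. Equivariance under $\mathbb R_{>0}$ comes from the symmetry $T(t)\mapsto\theta T(\theta t)$. ∎

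For classical $\mathfrak g$, a homeomorphism with these properties, equivariant even under $\mathbb R^\times$, is due to Chen and Nadler [5]. We do not claim that the two maps agree.

**7.3. Normality.** Regard $\mathfrak{so}(7,\mathbb C)$ as a real Lie algebra, and let $\mathcal O$ be the nilpotent orbit with partition $(3,2,2)$. By Kraft and Procesi [13], near a point of the orbit $(3,1^4)$ the closure $\overline{\mathcal O}$ is the product of a manifold with two quadric cones meeting at their vertex. It is thus locally disconnected by a closed subset of real codimension four.

This cannot happen in a normal complex space, whose regular part is a dense manifold that is connected near every point. So $\overline{\mathcal O}$ is not homeomorphic to a normal complex space. Hence no choice of complex structure can make the normality statement of [9] hold for all orbits.

Two questions remain open. We have not determined the algebra $R$ when $Z$ is not weakly normal. Nor do we know whether $C^\infty(X)$ is always generated, under smooth composition, by finitely many functions.

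## References

1. R. Bielawski, *Lie groups, Nahm's equations and hyperkähler manifolds*, arXiv:math/0509515.
2. O. Biquard, *Sur les équations de Nahm et la structure de Poisson des algèbres de Lie semi-simples complexes*, Math. Ann. 304 (1996), 253–276.
3. O. Biquard, *Extended correspondence of Kostant–Sekiguchi–Vergne*, preprint.
4. R. Brylinski, *Instantons and Kaehler geometry of nilpotent orbits*, arXiv:math/9811032.
5. T.-H. Chen and D. Nadler, *Real and symmetric matrices*, Duke Math. J. 172 (2023); arXiv:2006.10279.
6. D. H. Collingwood and W. M. McGovern, *Nilpotent orbits in semisimple Lie algebras*, Van Nostrand Reinhold, 1993.
7. S. K. Donaldson, *Nahm's equations and the classification of monopoles*, Comm. Math. Phys. 96 (1984), 387–407.
8. H. Grauert and R. Remmert, *Coherent analytic sheaves*, Springer, 1984.
9. J. Huebschmann, *Kähler spaces, nilpotent orbits, and singular reduction*, arXiv:math/0104213 (numbering as in the version of August 2002).
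10. J. Huebschmann, *Finite-dimensional construction of self-duality and related moduli spaces over a closed Riemann surface as stratified holomorphic symplectic spaces*, arXiv:2108.01016.
11. B. Kostant and S. Rallis, *Orbits and representations associated with symmetric spaces*, Amer. J. Math. 93 (1971), 753–809.
12. A. G. Kovalev, *Nahm's equations and complex adjoint orbits*, Quart. J. Math. Oxford 47 (1996), 41–58.
13. H. Kraft and C. Procesi, *On the geometry of conjugacy classes in classical groups*, Comment. Math. Helv. 57 (1982), 539–602.
14. P. B. Kronheimer, *A hyper-Kählerian structure on coadjoint orbits of a semisimple complex group*, J. London Math. Soc. 42 (1990), 193–208.
15. P. B. Kronheimer, *Instantons and the geometry of the nilpotent variety*, J. Diff. Geom. 32 (1990), 473–490.
16. M. Mayrand, *Stratification of singular hyperkähler quotients*, arXiv:1807.05992.
17. R. W. Richardson and P. Slodowy, *Minimum vectors for real reductive algebraic groups*, J. London Math. Soc. 42 (1990), 409–429.
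18. J. Sekiguchi, *Remarks on real nilpotent orbits of a symmetric pair*, J. Math. Soc. Japan 39 (1987), 127–138.
19. M. Vergne, *Instantons et correspondance de Kostant–Sekiguchi*, C. R. Acad. Sci. Paris Sér. I 320 (1995), 901–906.
20. J. Bochnak, M. Coste and M.-F. Roy, *Real algebraic geometry*, Springer, 1998, §2.6.
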